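\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{ques}[teo]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exa}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\lpH}{\underline{\ell^p H}}
\newcommand{\del}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}
\Large Vanishing of $\ell^p$-cohomology in all degrees\\ and transportation of cycles
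\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{.5cm}
\centerline{\textsc{Abstract}}
\begin{center}
\parbox{12cm}{\small
We prove that an infinite finitely generated amenable group which is linear over a field of characteristic zero, or over a global field, has trivial reduced $\ell^p$-cohomology in every degree and for every $p\in\,]1,\infty[$. The same holds for finitely generated nilpotent-by-abelian groups of infinite Hirsch length, with no restriction on torsion, and for free solvable groups. The main step is a transport estimate: a cycle carried by a set of ``uniformly infinite codimension'' can be sent to infinity at a cost proportional to its norm.
\par\medskip\noindent\emph{Mathematics Subject Classification:} 20J06 (primary), 20F16, 20F69, 43A07, 43A15 (secondary).}
\end{center}

\section{Introduction}

The reduced $\ell^p$-cohomology spaces $\lpH^k(G)$ of a finitely generated group $G$ are quasi-isometry invariants. They are defined in all degrees $k$, without any finiteness assumption on $G$ (see Section \ref{s-def}). This paper is about the following question of Gromov \cite[\S 8]{Gro}.

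\begin{ques}\label{q-gromov}
If $G$ is infinite and amenable, does $\lpH^k(G)$ vanish for all $k\geq 0$ and all $p\in\,]1,\infty[$?
\end{ques}

Cheeger \& Gromov \cite{CG} settled the case $p=2$. For other exponents, most of the work has been done in degree one. Tessera \cite{Tes} proved that $\lpH^1(G)=0$ when $G$ has a controlled F{\o}lner sequence. Gournay \cite[Theorem 1.3]{Go-tr} extended this to transport amenable groups, \emph{i.e.}\ groups carrying almost invariant measures which stay at bounded transport cost from their translates by the generators. Vanishing in degree one is also known for Liouville groups, for amenable groups when $p\leq 2$ \cite{Go-bv}, and for many wreath products \cite{Go-lamp}. See \cite{Go-new} and \cite{Thom} for recent developments. In higher degrees, the general criterion known to us for $p\neq2$ asks for an infinite centre \cite[\S 8]{Gro} or, for groups of type $\mathrm{FP}_n$, for infinitely many finite conjugacy classes (Kappos \cite{Kap}). It covers the groups of polynomial growth.

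We answer Question \ref{q-gromov}, for all $k$ and $p$, for linear groups in characteristic zero.

\begin{teo}\label{t-lin}
Let $K$ be a field of characteristic zero or a global field. Let $G$ be an infinite finitely generated amenable subgroup of $\GL_n(K)$. Then $\lpH^k(G)=0$ for all $k\geq0$ and $p\in\,]1,\infty[$.
\end{teo}

In characteristic zero this is a special case of the next statement. Recall that the Hirsch length of a solvable group is the sum of the torsion-free ranks of the factors of its derived series.

\begin{teo}\label{t-nba}
Let $G$ be finitely generated and virtually nilpotent-by-abelian. Assume that $G$ has infinite Hirsch length, or that it has a non-trivial torsion-free normal subgroup. Then $\lpH^k(G)=0$ for all $k\geq0$ and $p\in\,]1,\infty[$.
\end{teo}

The method also applies to some groups which are far from linear, such as the free solvable groups of any derived length (Example \ref{ex-free}).

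\begin{teo}\label{t-fox}
Let $G$ be finitely generated, and let $N$ be a nilpotent normal subgroup such that $H=G/N$ is infinite. Assume that some crossed homomorphism $G\to\qq[H]$ does not vanish on $N$. Then $\lpH^k(G)=0$ for all $k\geq0$ and $p\in\,]1,\infty[$.
\end{teo}

Thus the conclusion of \cite[Theorem 1.3]{Go-tr} holds in all degrees for the basic examples of transport amenable groups: polycyclic groups, solvable Baumslag--Solitar groups and the lamplighter $\zz_2\wr\zz$. It also holds for groups such as $\zz\wr\zz$ which, by the erratum to \cite{Go-tr}, are not transport amenable.

Here is the idea. By duality, one has to approximate $\ell^q$-cycles by boundaries, where $q=p/(p-1)$. Truncating a cycle far from the origin leaves a small defect, and the problem is to fill this defect by a small chain. When the Hirsch length is infinite, the truncation can be placed so that, near each point of the defect, arbitrarily many independent directions are unused. The defect is then sent to infinity along these directions. They need not commute, but the price for this is polynomial, of a degree which depends only on $k$ and on the nilpotency class. Taking enough directions absorbs it. The case of finite rank is treated separately, with an invariant Fourier multiplier.

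The link between cohomology and transport comes from \cite{Go-tr}, and $\ell^q$-transport of mass to infinity is studied in degree one in \cite{Go-bv,Go-new}. The use of valuations and of affine quotients of solvable groups is classical, see \cite{BG} and \cite{Bre}. The flow used below is the P\'olya urn flow of Levin \& Peres \cite{LP}. In finite rank, we pass to a locally compact envelope, as Cornulier \& Tessera \cite{CT} do in degree one, and the multiplier plays the role of the central elements in \cite{Gro,Kap}.

Question \ref{q-gromov} is not settled here in general. In particular, the theorems above do not cover all transport amenable groups, nor linear groups over fields of positive characteristic and transcendence degree at least two.

\section{Notation and preliminaries}\label{s-def}

Fix $p\in\,]1,\infty[$ and let $q=p/(p-1)$. The group $G$ carries a word length $|\cdot|$, with balls $B_r$, and the metric $d(x,y)=|x^{-1}y|$. Functions are complex valued.

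A \emph{$k$-simplex} is a tuple $\sigma=(x_0,\dots,x_k)\in G^{k+1}$. Its boundary is $\del\sigma=\sum_i(-1)^i(x_0,\dots,\widehat{x_i},\dots,x_k)$, and $\del=0$ in degree $0$. A \emph{$k$-cochain} is a function on $G^{k+1}$ which, for every $R$, is $p$-summable on the simplices of diameter at most $R$. Cochains form a complex of Fr\'echet spaces for $\delta c=c\circ\del$, and
\[
\lpH^k(G)=\ker\delta\big/\overline{\operatorname{im}\delta}.
\]
This is the definition of Pansu \cite{Pan} and Elek \cite{El}. For $k=1$ it agrees with that of \cite{Go-tr}. We use the following fact \cite[\S 3]{BR}: if $G$ is quasi-isometric to a compactly generated, second countable, locally compact group $\widehat G$, then $\lpH^k(G)$ is isomorphic to the reduced continuous cohomology $\overline{H}{}^k_{\mathrm{ct}}(\widehat G,L^p(\widehat G))$ of the regular representation. In particular, one may pass to subgroups of finite index and divide by finite normal subgroups.

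A \emph{$k$-chain of level $R$} is a $q$-summable function on the $k$-simplices of diameter at most $R$. Its \emph{vertices} are those of the simplices in its support. The operator $\del$ is bounded on the chains of a given level. The chains of all levels form the dual of the space of cochains, and the annihilator of the coboundaries consists of the cycles. The Hahn--Banach theorem therefore gives:

\begin{lem}\label{l-dual}
$\lpH^k(G)=0$ if and only if $\langle c,z\rangle=0$ for every $k$-cocycle $c$ and every $k$-cycle $z$ of any level.
\end{lem}

Call a cycle \emph{negligible} if it pairs to zero with all cocycles. Boundaries are negligible, and so are $\ell^q$-limits of negligible cycles of a fixed level. Since $0$-cocycles are constant, $\lpH^0(G)=0$ whenever $G$ is infinite.

We will need polynomial fillings in nilpotent groups. The important feature of the next lemma is that the exponent does not depend on the rank.

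\begin{lem}\label{l-nil}
For all $\kappa\geq1$ and $k\geq0$ there is $\mu=\mu(\kappa,k)\in\nn$ with the following property. Let $L$ be a finitely generated nilpotent group of class at most $\kappa$ with a word metric, let $\beta:L\to\zz^d$ be a homomorphism, and let $r\geq1$. Then there is $r'$ such that the following holds for all $n\geq1$.

Let $z$ be a finitely supported $k$-cycle of level $r$ in $L$, with coefficients of sum zero if $k=0$, whose vertices satisfy $|l|\leq n$ and $\|\beta(l)\|\leq r$. Then $z=\del y$, where $y$ has level $r'$, $\|y\|_1\leq r'n^\mu\|z\|_1$, and the vertices of $y$ satisfy $|l|\leq r'n^\mu$ and $\|\beta(l)\|\leq r'$.
\end{lem}

\begin{proof}
Constants $C$ may depend on everything except $n$ and $z$. By Mal'cev's theorems \cite[Chapter II]{Rag}, $L$ maps with finite kernel onto a cocompact lattice of a simply connected nilpotent Lie group $\mathbf L$ of class at most $\kappa$, and $\beta$ extends to a homomorphism $\mathbf L\to\rr^d$. Identify $\mathbf L$ with its Lie algebra, so that $\beta$ becomes linear. Choose a Euclidean norm on the Lie algebra, and give $\mathbf L$ the corresponding left-invariant Riemannian metric.

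By the Baker--Campbell--Hausdorff formula, $d(1,\xi)\leq\|\xi\|\leq C(1+d(1,\xi))^\kappa$, and the Euclidean and Riemannian norms of tangent vectors at $\xi$ differ by a factor at most $C(1+\|\xi\|)^\kappa$. Consider the contraction $(t,\xi)\mapsto t\xi$, $t\in[0,1]$, on the Riemannian ball of radius $n$. Its differential has norm at most $Cn^{2\kappa^2}$, its image lies in the ball of radius $Cn^\kappa$, and it does not increase $\|\beta\|$.

As $\mathbf L$ is contractible, the map $L\to\mathbf L$ extends to an $L$-equivariant chain map $S$ from finite chains of level $r$ to smooth singular chains of $\mathbf L$. In the other direction we use Whitney's construction. Take a partition of unity $(f_l)_{l\in L}$ made of the translates of a smooth compactly supported function and, for a smooth singular $j$-chain $\zeta$, put
\[
(W\zeta)(l_0,\dots,l_j)=\int_\zeta f_{l_0}\,df_{l_1}\wedge\dots\wedge df_{l_j}.
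\]
By Stokes' formula and $\sum_l df_l=0$, this is a chain map. The chain $W\zeta$ has bounded level, its vertices are at bounded distance from the image of $\zeta$, and $\|W\zeta\|_1$ is at most $C$ times the mass of $\zeta$.

The map $WS$ preserves the augmentation, and the complex of all finite chains of $L$ is a free resolution of the trivial module. Hence $\Id-WS=\del h+h\del$ for an equivariant $h$. There are finitely many orbits of $k$-simplices of diameter at most $r$. So $\|hz\|_1\leq C\|z\|_1$, the level of $hz$ is bounded, and its vertices are at bounded distance from those of $z$.

Let $\zeta$ be the cone over $Sz$ swept out by the contraction, oriented so that $\del W\zeta=WSz$. (The tip contributes nothing: $W$ kills constant simplices if $k\geq1$, and the coefficients have sum zero if $k=0$.) Its mass is at most $Cn^{2\kappa^2(k+1)}\|z\|_1$. Then $y=hz+W\zeta$ is as required, with $\mu=2\kappa^2(k+1)$.
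\end{proof}

\section{A criterion for transport to infinity}\label{s-crit}

In this section $N$ is a normal subgroup of $G$ which is nilpotent of class at most $\kappa$, and $\pi:G\to H=G/N$ is the projection. The group $H$ carries the quotient word metric, with balls $B^H_r$. For $h\in H$, fix a lift $\gamma(h)\in G$ of the same length.

Let $V$ be a $\qq$-vector space with a linear action of $H$, and let $\alpha:G\to V$ be a crossed homomorphism:
\[
\alpha(xy)=\alpha(x)+\pi(x)\alpha(y).
\]
The restriction of $\alpha$ to $N$ is a homomorphism, and $\alpha(xux^{-1})=\pi(x)\alpha(u)$ for $u\in N$. So $N_0=N\cap\alpha^{-1}(0)$ is normal in $G$, and $N/N_0\cong\alpha(N)$. Write $\bar d(x,y)$ for the distance between the images of $x$ and $y$ in $G/N_0$. Then
\begin{equation}\label{e-bar}
\bar d(x,y)\leq r\quad\Longrightarrow\quad\alpha(y)\in\alpha(x)+\pi(x)\alpha(B_r).
\end{equation}

For a subspace $\Lambda\subset V$ and a subset $D\subset H$, put
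\[
X(\Lambda,D)=\alpha^{-1}(\Lambda)\cap\pi^{-1}(D),\qquad
\Lambda[D,r]=\Lambda+\operatorname{span}\big(D\,\alpha(B_r)\big).
\]

\begin{dfn}
Let $\rho:\nn\to\nn$. The pair $(\Lambda,D)$ is \emph{$\rho$-thin} if, for all $g\in D$ and $m\in\nn$, the image of $g\,\alpha(N\cap B_{\rho(m)})$ in $V/\Lambda$ spans a space of dimension at least $m$. It is \emph{thin} if it is $\rho$-thin for some $\rho$.
\end{dfn}

\begin{prop}\label{p-fill}
Given $\rho$, $R$ and $k\geq0$, there are $R'$ and $C$ with the following property. If $(\Lambda,D)$ is $\rho$-thin and $b$ is a $k$-cycle of level $R$ with vertices in $X(\Lambda,D)$, then $b=\del y$, where $y$ has level $R'$, has its vertices in $X(\Lambda[D,R'],D)$, and satisfies $\|y\|_q\leq C\|b\|_q$.
\end{prop}

\begin{proof}
Put $s_0=1$, $s_j=(1+\mu(\kappa,j-1))s_{j-1}$ and $s=s_{k+1}$. Choose $m$ with
\begin{equation}\label{e-m}
(m-1)(q-1)>sq+1,
\end{equation}
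and let $w=\rho(m|B^H_{2R}|)$. From now on, ``bounded'' means bounded independently of $\Lambda$, $D$, $b$ and of the cell under consideration.

\smallskip
\emph{Step 1: the directions.} Enumerate $D$. For each $g\in D$ in turn, choose $u_{g,1},\dots,u_{g,m}\in N\cap B_w$ such that the vectors $g\alpha(u_{g,i})$ are linearly independent modulo $\Lambda$ and the vectors already chosen at points within distance $2R$ of $g$. This is possible by thinness. Then
\begin{equation}\label{e-ind}
\parbox{10.5cm}{for every $h\in H$, the vectors $g\alpha(u_{g,i})$ with $g\in D\cap hB^H_R$ and $1\leq i\leq m$ are linearly independent modulo $\Lambda$.}
\end{equation}

\emph{Step 2: transport in a model where the directions commute.} View $\nn^m$ as a graph with origin $o$. For a vertex or an edge $\varepsilon$, let $|\varepsilon|$ be the largest $\ell^1$-norm of a vertex of $\varepsilon$. Consider the random path from $o$ which increases the $i$-th coordinate of its position $a$ with probability $(a_i+1)/(|a|+m)$. By induction, its position at time $n$ is uniform among the $\binom{n+m-1}{m-1}$ vertices of norm $n$. Give each edge, oriented towards $o$, the probability that the path uses it. This defines a $1$-chain $\varphi$ with $\del\varphi=o$. By \eqref{e-m},
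\begin{equation}\label{e-flow}
\sum_\varepsilon|\varphi(\varepsilon)|^q(1+|\varepsilon|)^{sq}\leq\sum_{n\geq0}\binom{n+m-1}{m-1}^{1-q}(2+n)^{sq}<\infty.
\end{equation}

A \emph{cube} is a family $e=(e_g)_{g\in D}$ of vertices or edges of $\nn^m$ such that $\supp e=\{g: e_g\neq o\}$ is finite. Let $\cK$ be the complex whose cells are the products $\theta=e\otimes\sigma$, where $e$ is a cube, $\sigma$ is a simplex of diameter at most $R$ in $\pi^{-1}(D)$, and $\supp e\cup\pi(\sigma)$ has diameter at most $R$. The boundary is that of a tensor product, the factors being ordered by the enumeration of $D$. Let $\cK_\Lambda$ be the subcomplex where $\sigma$ has its vertices in $X(\Lambda,D)$. Put
\[
n(\theta)=1+\sum_g|e_g|,\qquad\|f\|_{q,s}^q=\sum_\theta|f(\theta)|^q\,n(\theta)^{sq}.
\]
In each degree, a cell has boundedly many faces and cofaces, and $n$ changes by at most $1$ from a cell to a face. So $\del$ is bounded for $\|\cdot\|_{q,s}$. Identify $\sigma$ with its product by the cube of empty support. Then $b$ is a cycle of $\cK_\Lambda$. We claim that
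\begin{equation}\label{e-model}
b=\del f\quad\text{for a chain $f$ of $\cK_\Lambda$ with }\|f\|_{q,s}\leq C\|b\|_q.
\end{equation}

On the cells with $g\notin\supp e$, let $h_g$ replace the factor $e_g=o$ by $\varphi$, with sign $(-1)^l$, where $l$ is the number of edges among the preceding factors. Since $\del\varphi=o$, one has $\del h_g+h_g\del=\Id$ in the tensor product. By \eqref{e-flow}, $h_g$ is bounded for $\|\cdot\|_{q,s}$. If $e\otimes\sigma$ is in $\cK_\Lambda$ and $g\in\pi(\sigma)$, then $h_g(e\otimes\sigma)$ is a chain of $\cK_\Lambda$.

Colour $D$ with colours $1,\dots,J=|B^H_R|$ so that distinct points within distance $R$ have different colours. We construct cycles $b^0=b,b^1,\dots,b^J$ such that, for the cells $e\otimes\sigma$ of $b^j$, the set $\supp e$ has only colours $\leq j$ and the set $\pi(\sigma)$ has only colours $>j$. For $g$ of colour $j$, let $b_g$ be the restriction of $b^{j-1}$ to the cells with $g\in\pi(\sigma)$. The chains $b_g$ have disjoint supports, and so do the chains $h_gb_g$. Put $f^j=\sum_gh_gb_g$ and
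\[
b^j=b^{j-1}-\del f^j=\Big(b^{j-1}-\sum_gb_g\Big)+\sum_gh_g\del b_g.
\]
A cell with $g\in\pi(\sigma)$ has the same coefficient in $\del b_g$ as in $\del b^{j-1}=0$. Hence $b^j$ has the required property. The norms of $f^j$ and $b^j$ are at most a bounded multiple of that of $b^{j-1}$. Finally $b^J=0$, because $\pi(\sigma)$ is never empty. This proves \eqref{e-model} with $f=\sum_jf^j$.

\smallskip
\emph{Step 3: mapping the model to $G$.} The group $N$ acts freely on the cells of $\cK$, by left translation of $\sigma$. A $0$-cell is a pair $(\ba,x)$, where $\ba=(a_{g,i})$ is a family of natural numbers. Put
\[
\psi(\ba,x)=x\prod_{g\in\supp\ba}\ \prod_{i=1}^m\big(\gamma_g\,u_{g,i}\,\gamma_g^{-1}\big)^{a_{g,i}},\qquad\gamma_g=\gamma(\pi(x)^{-1}g)\in B_R.
\]
This map is $N$-equivariant, $\pi(\psi(\ba,x))=\pi(x)$, and
\begin{equation}\label{e-t}
\alpha(\psi(\ba,x))=\alpha(x)+t(\ba),\qquad\text{where }t(\ba)=\sum_{g,i}a_{g,i}\,g\alpha(u_{g,i}).
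\end{equation}
In $G/N_0$, the point $\psi(\ba,x)$ is the left translate of $x$ by $t(\ba)\in\alpha(N)\cong N/N_0$. So the images of the vertices of a $j$-cell are within $\bar d$-distance $R+j(w+2R)$ of each other.

We extend $\psi$ to an $N$-equivariant chain map $\Psi$ in degrees $j\leq k+1$, with $\Psi\sigma=\sigma$. It will have the following properties, for some bounded integers $r_j\geq w$. For a $j$-cell $\theta=e\otimes\sigma$, with $n=n(\theta)$ and $x_0$ the first vertex of $\sigma$, the chain $\Psi\theta$ is finite, has level $r_j$, satisfies $\|\Psi\theta\|_1\leq r_jn^{s_j}$, and each of its vertices $x$ satisfies
\begin{enumerate}
\item[(i)] $\pi(x)\in\pi(\sigma)$;
\item[(ii)] $x\in x_0\,(N\cap B_{r_j})^{l}\,B_{r_j}$, where $l=r_jn^{s_j}$;
\item[(iii)] $x$ is within $\bar d$-distance $r_j$ of the image under $\psi$ of every vertex of $\theta$.
\end{enumerate}
This holds for $j=0$, and for the cells with $\supp e=\varnothing$.

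Let $j\geq1$ and let $\theta$ represent one of the other $N$-orbits of $j$-cells. Then $z=\Psi\del\theta$ is a cycle, with coefficients of sum zero if $j=1$, and $\|z\|_1\leq Cn^{s_{j-1}}$. Since $N$ is normal, $B_R(N\cap B_r)^l\subset(N\cap B_{r+2R})^lB_R$. So the vertices of $z$ satisfy (i)--(iii) relative to $\theta$, with the exponent $s_{j-1}$ and a larger constant.

By (i), the map $x\mapsto x\gamma(\pi(x)^{-1}\pi(x_0))$ moves the vertices of $z$ by at most $R$. It sends $z$ to a cycle $z'$ in $x_0N$. The usual prism gives $z-z'=\del P$, where $P$ has bounded level, $\|P\|_1\leq j\|z\|_1$, and the vertices of $P$ are vertices of $z$ or their images.

Let $x_*=\psi(\ba,x_0)$ for a vertex $\ba$ of $e$. For a large enough bounded $r$, the cycle $x_*^{-1}z'$ lies in the nilpotent group $L$ generated by $N\cap B_r$, and has level $1$ for this generating set. Its vertices have length at most $Cn^{s_{j-1}}$ in $L$ by (ii), and their images under $\alpha$ lie in the finite set $\alpha(B_r)$ by (iii). Note that $L$ does not depend on $\theta$, $\Lambda$ or $D$. Apply Lemma \ref{l-nil} to the homomorphism $\alpha:L\to\alpha(L)\cong\zz^d$. It gives a filling $y'$ of $x_*^{-1}z'$ of bounded level, whose $\ell^1$-norm is at most $Cn^{s_j}$. The vertices of $y'$ have length at most $Cn^{s_j}$ in $L$, and they lie in a fixed finite set of cosets of $L\cap N_0$. Then $\Psi\theta=P+x_*y'$ has all the required properties. Extend by equivariance.

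\smallskip
\emph{Step 4: the cost.} Let $j\in\{k,k+1\}$. For a $j$-simplex $\tau$ of $G$ and a $j$-cell $\theta$ of $\cK_\Lambda$, put $A(\tau,\theta)=|(\Psi\theta)(\tau)|\,n(\theta)^{-s}$. By Step 3, $\sum_\tau A(\tau,\theta)\leq r_j$.

Now fix $\tau$ and a vertex $x$ of $\tau$, and suppose that $A(\tau,e\otimes\sigma)\neq0$. By (i), $\supp e\cup\pi(\sigma)\subset\pi(x)B^H_R$. So $\sigma$ belongs to one of boundedly many $N$-orbits. Let $\ba$ be a vertex of $e$. Since $\alpha$ maps the vertices of $\sigma$ to $\Lambda$, (iii), \eqref{e-bar} and \eqref{e-t} give
\[
t(\ba)\in\alpha(x)+\pi(x)\alpha(B_{r_j})+\Lambda.
\]
By \eqref{e-ind}, this leaves at most $|B_{r_j}|$ possibilities for $\ba$, hence boundedly many for $e$. For a given $e$ and a given orbit, equivariance yields
\[
\sum_{u\in N}\big|\Psi(e\otimes u\sigma)(\tau)\big|=\sum_{u\in N}\big|\Psi(e\otimes\sigma)(u^{-1}\tau)\big|\leq\|\Psi(e\otimes\sigma)\|_1\leq r_j\,n(e\otimes\sigma)^s.
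\]
So $\sum_\theta A(\tau,\theta)$ is bounded as well. By Schur's test, $\Psi$ is bounded from the chains of $\cK_\Lambda$, with the norm $\|\cdot\|_{q,s}$, to $\ell^q$. It commutes with $\del$, by density of the finite chains.

Take $y=\Psi f$, with $f$ as in \eqref{e-model}, and $R'=r_{k+1}$. Then $\del y=\Psi b=b$ and $\|y\|_q\leq C\|b\|_q$. The vertices of $y$ lie in $X(\Lambda[D,R'],D)$ by (i), (iii), \eqref{e-bar} and \eqref{e-t}.
\end{proof}

For $Y\subset G$, let $\del_RY$ be the set of points of $Y$ within distance $R$ of $G\setminus Y$.

\begin{cor}\label{c-cut}
Let $z$ be a $k$-cycle of level $R$, where $k\geq1$, and let $Z$ be its set of vertices. Let $Y_n$ be increasing sets with union $G$, let $\Lambda_n\supset\alpha(Y_n)$ be subspaces, and let $D_n=\pi(\del_RY_n)$. Assume that the pairs $(\Lambda_n,D_n)$ are $\rho$-thin for one and the same $\rho$. Then $z$ is the $\ell^q$-limit of cycles $z_n$ of a fixed level $R'$ with vertices in $X\big(\Lambda_n[D_n,R'],\pi(Y_n\cap Z)\big)$.
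\end{cor}

\begin{proof}
Let $z_n'$ be the restriction of $z$ to the simplices contained in $Y_n$. Then $z'_n\to z$, so $b_n=\del z_n'\to0$. Since also $b_n=-\del(z-z_n')$, the vertices of $b_n$ lie in $Z\cap\del_RY_n$. Apply Proposition \ref{p-fill} to the $\rho$-thin pair $(\Lambda_n,\pi(Z\cap\del_RY_n))$. It gives $y_n$ of a fixed level with $\del y_n=b_n$ and $\|y_n\|_q\leq C\|b_n\|_q\to0$. Take $z_n=z_n'-y_n$.
\end{proof}

\section{Proof of the theorems}\label{s-proof}

\begin{proof}[Proof of Theorem \ref{t-fox}]
Let $V=\qq[H]$, and let $\alpha$ be the given crossed homomorphism. Pick $u\in N$ with $\alpha(u)\neq0$. After conjugating $u$, one has $1\in\supp\alpha(u)\subset B^H_l$ for some $l$.

Let $z$ be a cycle of level $R$ and degree $k\geq1$. Choose $r$ such that $\supp\alpha(x)\subset B^H_r$ for $x\in B_R$. Let $S_n$ be the union of $B^H_n$ and of the finite components of its complement in the Cayley graph of $H$. This is an increasing sequence of finite sets. Let $\Lambda_n$ be the span of $S_n$, and
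\[
Y_n=\{x\in G:\ \alpha(x)\in\Lambda_n,\ \pi(x)B^H_r\subset S_n\}.
\]
If $x\in Y_n$, then $\alpha(xB_R)\subset\Lambda_n$. So every $g\in D_n=\pi(\del_RY_n)$ is within distance $R+r$ of $H\setminus S_n$.

Hence an infinite simple path in $H\setminus S_n$ starts within distance $R+r$ of $g$. Among its first $m|B^H_l|$ vertices there are $m$ points $h_1,\dots,h_m$ at mutual distance greater than $l$. The coefficient of $h_j$ in $h_i\alpha(u)$ is non-zero exactly when $i=j$, so the vectors $h_i\alpha(u)$ are independent modulo $\Lambda_n$. Moreover $h_i\alpha(u)=g\,\alpha(\gamma_iu\gamma_i^{-1})$, where $\gamma_i=\gamma(g^{-1}h_i)$ has length at most $R+r+m|B^H_l|$. Thus $(\Lambda_n,D_n)$ is $\rho$-thin with $\rho$ independent of $n$.

By Corollary \ref{c-cut}, $z$ is a limit of cycles $z_n$ of a fixed level, each with vertices in some $X(\Lambda,D)$, where $\Lambda$ is finite dimensional and $D$ is finite. Such a pair is thin, since $\alpha(N)$ spans a space of infinite dimension. So $z_n$ is a boundary by Proposition \ref{p-fill}, and $z$ is negligible. Lemma \ref{l-dual} concludes.
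\end{proof}

When $H$ is abelian, the truncations are provided by valuations.

\begin{prop}\label{p-inf}
If $G$ is finitely generated, nilpotent-by-abelian and of infinite Hirsch length, then $\lpH^k(G)=0$ for all $k$.
\end{prop}

\begin{proof}
\emph{Step 1: an affine action.} Let $N$ be nilpotent and normal, with $H=G/N$ abelian. As $H$ is finitely presented, $M=(N/[N,N])\otimes\qq$ is a finitely generated $\qq[H]$-module. The lower central factors of $N$ are quotients of tensor powers of $N/[N,N]$, so $\dim_\qq M=\infty$. By the Nullstellensatz, the support of $M$ has positive dimension. It therefore contains a prime $\mathfrak p$ such that $\qq[H]/\mathfrak p$ has dimension one.

The fraction field $K$ of $\qq[H]/\mathfrak p$ is a function field in one variable over $\qq$. Let $\chi$ denote the natural character with values in $K^\times$, both of $H$ and of $G$. By Nakayama's lemma $M\otimes_{\qq[H]}K\neq0$. So there is a non-zero homomorphism $\lambda:N\to K$ with $\lambda(xux^{-1})=\chi(x)\lambda(u)$. Choose $x_1\in G$ with $\chi(x_1)$ transcendental, and put
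\[
\alpha(x)=\frac{\lambda(x_1xx_1^{-1}x^{-1})}{\chi(x_1)-1}.
\]
The identity $[x_1,xy]=[x_1,x]\cdot x[x_1,y]x^{-1}$ shows that $\alpha$ is a crossed homomorphism to $V=K$. It equals $\lambda$ on $N$.

Let $v_1,\dots,v_l$ be the normalised discrete valuations of $K$, trivial on $\qq$, such that $v_i\circ\chi\neq0$. There is at least one, since $\chi(x_1)$ has a pole. There are finitely many, since $G$ is finitely generated. Principal divisors have degree zero, so
\begin{equation}\label{e-prod}
\sum_i\deg(v_i)\,v_i\circ\chi=0.
\end{equation}

\emph{Step 2: thin pairs.} Let $v$ be one of the $v_i$. We claim that, for integers $a$ and $r$, the pair
\begin{equation}\label{e-pair}
\big(\{f\in K: v(f)\geq a\},\ \{g\in H: v(\chi(g))\leq a+r\}\big)
\end{equation}
is $\rho$-thin with $\rho$ independent of $a$. Choose $u\in N$ with $\alpha(u)\neq0$, and $x\in G$ with $v(\chi(x))<0$. For $g$ as in \eqref{e-pair}, the vectors $g\alpha(x^jux^{-j})=\chi(g)\chi(x)^j\alpha(u)$ have distinct valuations. These are smaller than $a$ as soon as $j>\max(0,r+v(\alpha(u)))$. Such vectors are independent over $\qq$ modulo $\{v\geq a\}$, which proves the claim.

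\smallskip
\emph{Step 3: truncation.} Let $z$ be a cycle of level $R$ and degree $k\geq1$, with set of vertices $Z$. Choose $r$ such that $|v(\chi(x))|\leq r$ and $v(\alpha(x))\geq-r$ for $x\in B_R$. Put
\[
\Lambda_n=\{f\in K: v(f)\geq-n-r\},\qquad Y_n=\{x\in G:\ \alpha(x)\in\Lambda_n,\ v(\chi(x))\geq-n\}.
\]
If $x\in Y_n$, then $\alpha(xB_R)\subset\Lambda_n$. So $-n\leq v\circ\chi\leq-n+r$ on $\del_RY_n$. By Step 2, Corollary \ref{c-cut} applies. It expresses $z$ as a limit of cycles $z_n$ of a fixed level. The vertices of $z_n$ project into $\pi(Z)$, and both $v\circ\chi$ and $v\circ\alpha$ are bounded below on them.

Apply this with $v=v_1$, then apply it to each approximating cycle with $v=v_2$, and so on. The lower bounds already obtained for the $v_i\circ\chi$ persist, because the projection of the vertices to $H$ can only shrink. It is thus enough to show that a cycle is negligible when $v_1\circ\chi,\dots,v_l\circ\chi$ and $v_l\circ\alpha$ are bounded below on its vertices. By \eqref{e-prod}, $v_l\circ\chi$ is then bounded above as well. So the vertices lie in $X(\Lambda,D)$ for a pair of the form \eqref{e-pair}, and the cycle is a boundary by Proposition \ref{p-fill}.
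\end{proof}

It remains to deal with groups in which the supply of directions is finite.

\begin{prop}\label{p-glob}
Let $G$ be finitely generated, $K$ a global field and $\chi:G\to K^\times$ a character whose image generates the field $K$. Let $\mathcal O\subset K$ be the subring generated by $\chi(G)$. Assume that $G$ has a normal subgroup $A\cong(\mathcal O,+)$ on which conjugation by $x$ is multiplication by $\chi(x)$. Then $\lpH^k(G)=0$ for all $k$.
\end{prop}

\begin{proof}
Let $S$ be the finite set made of the archimedean places of $K$ and of the places $v$ with $|\chi|_v\not\equiv1$. The integral closure of $\mathcal O$ is the ring of $S$-integers. It is a finitely generated $\mathcal O$-module, and the proper quotients of $\mathcal O$ are finite, so it contains $\mathcal O$ with finite index. Hence $A$ is a cocompact lattice in $K_S=\prod_{v\in S}K_v$. The locally compact group
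\[
\widehat G=(K_S\rtimes_\chi G)\big/\{(-a,a):a\in A\}
\]
contains $K_S$ as an open normal subgroup, and $G$ as a cocompact lattice. By Section \ref{s-def}, it suffices to show that $\overline H{}^k_{\mathrm{ct}}(\widehat G,E)=0$, where $E=L^p(\widehat G)$.

As a $K_S$-module, $E$ is an $\ell^p$-sum of copies of $L^p(K_S)$, so the Fourier multipliers of $L^p(K_S)$ act on it. Identify $K_S$ with its dual and let $\Omega(\xi)=\prod_{v\in S}|\xi_v|_v$. Let $M_t$ be the multiplier with symbol $\Omega^{it}$, $t\in\rr$. Its norm on $L^p$ is at most polynomial in $t$. For an archimedean factor this is Mikhlin's theorem \cite[Chapter IV]{St}. For a non-archimedean factor, the indicators of the balls around $0$ are the symbols of nested conditional expectations, so $|\xi_v|_v^{it}$ is the symbol of a martingale transform, and Burkholder's inequality \cite{Bu} applies. The group $M_t$ is strongly continuous on $L^2$, hence on $L^p$ by interpolation. By the product formula, $\Omega$ is invariant under $\chi(G)$. So $M_t$ commutes with $\widehat G$.

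Take $f\in C_c^\infty(\rr)$ with $f(0)=1$, and write $f(s)=\int F(t)e^{ist}dt$, where $F$ is a Schwartz function. The operators $T_n=\int F(t)M_{t/n}\,dt$ commute with $\widehat G$, are uniformly bounded, and tend strongly to $\Id$. So, for a continuous cocycle $c$, the cocycles $T_nc$ tend to $c$ uniformly on compact sets. We show that $T_nc$ is a coboundary, by proving that $E_n=\overline{T_nE}$ has no cohomology.

The symbol $f(n^{-1}\log\Omega)$ of $T_n$ vanishes near $\xi=0$. Hence some function in $L^1(K_S)$ of integral $1$ acts by zero on $E_n$. Approximating it, we find $\phi\in C_c(K_S)$ of integral $1$ which acts on $E_n$ by an operator $\Phi$ of norm less than $1$. Since $K_S$ is abelian, each of its elements acts on the continuous cochains of $K_S$ by a map homotopic to the identity, through the prism homotopy. Integrating against $\phi$ shows that $\Id-\Phi$ induces zero on $H^*_{\mathrm{ct}}(K_S,E_n)$. As $\Id-\Phi$ is an automorphism of the $K_S$-module $E_n$, this cohomology vanishes in all degrees. The Hochschild--Serre spectral sequence \cite[IX.4.3]{BW}, which is valid for a Fr\'echet module when the cohomology of the normal subgroup is Hausdorff, now gives $H^*_{\mathrm{ct}}(\widehat G,E_n)=0$.
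\end{proof}

\begin{proof}[Proof of Theorem \ref{t-nba}]
Both hypotheses pass to subgroups of finite index, so let $N$ be nilpotent and normal with $G/N$ abelian. By Proposition \ref{p-inf}, we may assume that the Hirsch length is finite. Let $M\neq1$ be a torsion-free normal subgroup. If $M\cap N\neq1$, then $M$ meets the centre of $N$ in a non-trivial subgroup $A_0$. Otherwise $[G,M]\subset M\cap N=1$, and we put $A_0=M$.

In both cases $A_0$ is a non-trivial torsion-free abelian normal subgroup of finite rank, on which $G$ acts through the abelian group $G/N$. A simple submodule of $A_0\otimes\qq$ is then a line over a number field $K$, on which $G$ acts by a character whose image generates $K$. A non-zero element of $A_0$ on this line generates a normal subgroup $A$ as in Proposition \ref{p-glob}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-lin}]
By the Tits alternative \cite{Tits}, $G$ is virtually solvable. By the Lie--Kolchin--Mal'cev theorem \cite[Chapter 3]{Weh}, we may assume that $G$ is upper triangular, after passing to a subgroup of finite index and to a finite extension of $K$. In characteristic zero, $G$ is virtually torsion-free by Selberg's lemma \cite[Chapter 4]{Weh}, and Theorem \ref{t-nba} applies.

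Let now $K$ be a global field of positive characteristic. Let $N_j$ consist of the unipotent elements of $G$ whose first $j-1$ superdiagonals vanish. If $N_1$ is finite, then $G$ is quasi-isometric to some $\zz^d$ with $d\geq1$, a case already treated. Otherwise take the largest $j$ for which $N_j$ is infinite, and divide $G$ by the finite group $N_{j+1}$. The infinite normal subgroup $M=N_j/N_{j+1}$ embeds in $K^{n-j}$, and $G$ acts on the coordinates by characters $\chi_i$ of $H=G/N_1$. Passing to a subgroup of finite index, we may assume that each $\chi_i$ is trivial or has infinite image.

If $M$ is central, then translation by $a\in M$ is at bounded distance from the identity, so a cycle $z$ is homologous to $az$. For a cocycle $c$ we get $\langle c,z\rangle=\langle c,az\rangle$, which tends to $0$ as $a\to\infty$. This is the argument of \cite{Gro,Kap}.

If $M$ is not central, then $[G,M]$ is a non-zero $\zz[H]$-module whose coordinates vanish wherever $\chi_i$ is trivial. It has an associated prime. This prime is an intersection of kernels of maps $\chi_i:\zz[H]\to K$ with $\chi_i(H)$ infinite, so it is one of these kernels. Thus $[G,M]$ contains a submodule isomorphic to the ring generated by $\chi_i(G)$. The fraction field of this ring is an infinite subfield of $K$, hence a global field, and Proposition \ref{p-glob} applies.
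\end{proof}

\section{Examples}

\begin{exa}
Theorem \ref{t-lin} applies to infinite polycyclic groups, to solvable Baumslag--Solitar groups, to $\zz_2\wr\zz$ and to $\zz\wr\zz^d$. It also applies to Baumslag's finitely presented group \cite{Bau}
\[
\zz[x,x^{-1},(1+x)^{-1}]\rtimes\zz^2,
\]
where the generators of $\zz^2$ multiply by $x$ and by $1+x$. This group has infinite Hirsch length and no non-trivial finite conjugacy class. The proof truncates a cycle three times, at the places $0$, $-1$ and $\infty$ of $\qq(x)$.
\end{exa}

\begin{exa}
Let $G$ be finitely generated and metabelian. Then $[G,G]$ is a Noetherian module, so its torsion subgroup has a finite exponent $e$, and the $e$-th powers in $[G,G]$ form a torsion-free normal subgroup. So Theorem \ref{t-nba} applies whenever $[G,G]$ is not a torsion group.
\end{exa}

\begin{exa}\label{ex-free}
Let $F$ be a free group of finite rank, and let $M\neq1$ be a normal subgroup of infinite index. Let $M_1$ be a term of the lower central series of $M$ other than $M$ itself. The Fox derivatives $F\to\zz[F/M]$ are crossed homomorphisms which factor through $F/[M,M]$. By Magnus' theorem \cite{Mag}, they do not all vanish on $M$. So Theorem \ref{t-fox} applies to $F/M_1$, whether or not $F/M$ is amenable. Taking for $M$ a term of the derived series of $F$ and $M_1=[M,M]$, one obtains the non-abelian free solvable groups of any finite rank and any derived length.
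\end{exa}

\end{document}
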